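\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\si}{\mathfrak{s}}
\newcommand{\co}{\mathfrak{c}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\title{Localization and Sharp Functional Inequalities\\ on Metric Measure Spaces of Negative Effective Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a needle decomposition theorem for metric measure spaces which satisfy the reduced curvature-dimension condition with negative effective dimension $N$. The space is only assumed to be complete and separable, with finite measure and, if the curvature bound is negative, with diameter below the natural threshold. Geodesics may branch, and the space need not be locally compact. Given a function of mean zero, we write the measure as a superposition of one-dimensional model measures, with the same curvature and dimension parameters, on each of which the function has mean zero. Consequently the sharp Poincar\'e inequalities found by Calderon on manifolds, including their change of regime at $N=-1$, hold on all such spaces. So do the sharp $p$-Poincar\'e, isoperimetric and Brunn--Minkowski inequalities. The needles are constructed as the routes of a traffic equilibrium, and the curvature bound is used to show that no congestion occurs.
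\end{abstract}

\section{Introduction}

\subsection{Curvature-dimension-diameter conditions in negative dimension}

Throughout, $(X,d)$ is a complete separable metric space and $\mm$ is a Borel probability measure on $X$ with full support. We write $\si_\kappa$ for the solution of $\si''+\kappa\si=0$ with $\si(0)=0$, $\si'(0)=1$, and put $\co_\kappa=\si_\kappa'$. For $n<0$ set
\[
S_n(\mu)=\int\rho^{1-1/n}\,d\mm\quad(\mu=\rho\,\mm),\qquad
\sigma^{(t)}_{K,n}(\theta)=\frac{\si_{K/n}(t\theta)}{\si_{K/n}(\theta)},
\]
with $S_n(\mu)=\infty$ if $\mu$ is not absolutely continuous.

\begin{defn}\label{def:CDD}
Let $K\in\R$, $N<0$ and $D\in(0,\infty]$, with $D<\pi\sqrt{N/K}$ if $K<0$. The space $(X,d,\mm)$ satisfies $CDD^*(K,N,D)$ if $\diam X\le D$ and the following holds. For any probability measures $\mu_i=\rho_i\mm$ ($i=0,1$) with bounded supports and finite $S_N$, there are a $W_2$-geodesic $(\mu_t)$ and an optimal coupling $\pi$ between them such that
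\begin{equation}\label{eq:CD}
S_N(\mu_t)\le\int\Big[\sigma^{(1-t)}_{K,N}(d(x,y))\rho_0(x)^{-1/N}+\sigma^{(t)}_{K,N}(d(x,y))\rho_1(y)^{-1/N}\Big]d\pi,\qquad 0<t<1.
\end{equation}
\end{defn}

This is Ohta's reduced condition \cite{Oht1}, required here for the single exponent $N$. It follows from his condition $CD(K,N)$. The restriction on $D$ is the one which keeps the coefficients in \eqref{eq:CD} bounded. Examples include:
\begin{enumerate}
\item complete, geodesically convex weighted manifolds of unit mass with $Ric_N\ge K$ \cite{Oht1};
\item the heavy-tailed probability measures $V^{N-k}dx$ on $\R^k$, with $V>0$ convex and $K=0$, for an arbitrary norm.
\end{enumerate}
The non-smooth theory was developed in \cite{MRS,MR}. Singular spaces of negative effective dimension also arise in gravity compactifications \cite{DDMT}.

\subsection{The localization paradigm}

Localization reduces an inequality on $X$ to inequalities on weighted intervals. It goes back to Payne--Weinberger \cite{PW}, Gromov--Milman \cite{GM} and Lov\'asz--Simonovits \cite{LS}. For convex measures on linear spaces see Fradelizi--Gu\'edon \cite{FG} and Bobkov--Melbourne \cite{BM}. Klartag \cite{Kla} extended it to weighted Riemannian manifolds and Ohta \cite{Oht2} to Finsler manifolds, both allowing negative $N$. Calderon \cite{Cal} then reduced the one-dimensional problems to a class of model measures, and solved the Poincar\'e problem for $N\le0$.

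Cavalletti and Mondino \cite{CM1,CM2} proved localization for essentially non-branching metric measure spaces with $1<N<\infty$. Their proof disintegrates $\mm$ along a partition into transport rays. Besides non-branching, it uses local compactness and the contraction of measure towards a point. Neither is available when $N<0$; the loss of compactness is already noted as an obstacle for $N=\infty$ in \cite{BF}. To our knowledge, localization for $N<0$ was not known beyond the smooth and linear settings, even for non-branching spaces.

\begin{defn}\label{def:needle}
Let $u:X\to\R$ be $1$-Lipschitz and $n<0$. A probability measure $\nu$ is an \emph{$n$-needle along $u$} if either it is a Dirac mass, or $u$ maps $\supp\nu$ isometrically onto an interval $I$ and
\[
u_\sharp\nu=\ell(t)^n1_I(t)\,dt+\alpha\delta_e,\qquad \ell''+\tfrac Kn\ell=0,\qquad \ell>0\text{ in the interior of }I.
\]
Here $\alpha>0$ is allowed only if $e$ is an endpoint of $I$ with $\ell(e)=0$. An $(N-1)$-needle is called a \emph{model needle}. A finite measure $\nu$ is \emph{$f$-balanced} if $f\in L^1(\nu)$ and $\int\chi(u)f\,d\nu\ge0$ for every bounded continuous non-increasing $\chi$. In particular $\int f\,d\nu=0$.
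\end{defn}

Since $\ell^{N-1}$ is not integrable at a zero of $\ell$, a model needle other than a Dirac mass has no atom. Thus these are the model measures of \cite{Cal}, placed on geodesics of $X$. Our main result is the following.

\begin{thm}[Localization]\label{thm:main}
Assume that $(X,d,\mm)$ satisfies $CDD^*(K,N,D)$ with $N<0$, and let $f\in L^1(\mm)$ have mean zero. Then there are a $1$-Lipschitz function $u$ and a probability measure $q$ on $\PP(X)$ such that
\[
\mm=\int\nu\,dq(\nu)
\]
and $q$-a.e.\ $\nu$ is an $f$-balanced model needle along $u$.
\end{thm}

The needles may overlap. For model needles this is unavoidable even when $X$ is an interval, and it is harmless in applications.

\subsection{Functional inequalities}

Let $\mathfrak M_{K,N,D}$ be the class of probability measures $\ell^{N-1}dt$ on intervals of length at most $D$, where $\ell>0$ and $\ell''+\frac K{N-1}\ell=0$. Denote by $\lambda^{(p)}_{K,N,D}$ the infimum of their $p$-Poincar\'e constants, and by $\mathcal I_{K,N,D}$ the infimum of their isoperimetric profiles (see E.~Milman \cite{Mil}). We write $|\nabla\varphi|$ for the local Lipschitz constant and $\mm^+$ for the outer Minkowski content.

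\begin{thm}[Sharp inequalities]\label{thm:ineq}
Assume that $(X,d,\mm)$ satisfies $CDD^*(K,N,D)$ with $N<0$.
\begin{enumerate}
\item If $1<p<\infty$ and $\varphi$ is bounded and Lipschitz with $\int|\varphi|^{p-2}\varphi\,d\mm=0$, then
\[
\lambda^{(p)}_{K,N,D}\int|\varphi|^pd\mm\le\int|\nabla\varphi|^pd\mm .
\]
\item $\mm^+(A)\ge\mathcal I_{K,N,D}(\mm(A))$ for every Borel set $A$.
\item Let $A_0,A_1$ be compact sets of positive measure, $0<t<1$, and let $A_t$ be the set of their $t$-intermediate points. Let $\theta$ be the minimum (if $K\ge0$) or maximum (if $K<0$) of $d$ on $A_0\times A_1$, and put $\tau^{(t)}=t^{1/N}\sigma^{(t)}_{K,N-1}(\theta)^{1-1/N}$. Then
\[
\mm(A_t)\ge\big(\tau^{(1-t)}\mm(A_0)^{1/N}+\tau^{(t)}\mm(A_1)^{1/N}\big)^N .
\]
\end{enumerate}
\end{thm}

The constants in (1) and (2) are optimal, because the model intervals satisfy the hypothesis. For $p=2$ and $D<\infty$, Calderon \cite[Chapter 5]{Cal} proved that, with $\kappa=K/(N-1)$,
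\[
\lambda^{(2)}_{K,N,D}=\begin{cases}
\Lambda_{Poi}\big(\co_\kappa^{N-1},[-D/2,D/2]\big),&N\le-1,\\[2pt]
\lim_{\eps\downarrow0}\Lambda_{Poi}\big(\si_\kappa^{N-1},[\eps,\eps+D]\big),&-1\le N<0,
\end{cases}
\]
where $\Lambda_{Poi}(J,I)$ is the spectral gap of the density $J$ on $I$. In particular the bound $\pi^2/D^2$ holds when $K=0$ and $N\le-1$. For $K>0$ and no diameter bound,
\begin{equation}\label{eq:Lich}
\lambda^{(2)}_{K,N,\infty}=\frac{KN}{N-1}\quad(N\le-1),\qquad
\lambda^{(2)}_{K,N,\infty}=\frac{K(1-N)}4\quad(-1\le N<0).
\end{equation}
The first value is from \cite{KM,Oht1,Cal}. The second appears in \cite{Cal} as a limit, which we evaluate in Section \ref{sec:ineq}.

\subsection{The method and the structure of this work}

We regard a discretized needle as a route from $\{f>0\}$ to $\{f<0\}$ which deposits mass at the points it visits. A toll is charged wherever the total deposit exceeds $\mm$. Brouwer's theorem provides an equilibrium in the sense of Wardrop \cite{War}; for its relation to optimal transport see \cite{CJS}. The curvature condition forces the toll to vanish, and the equilibrium is then an approximate needle decomposition.

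Section \ref{sec:discrete} treats discrete needles and their limits, and Section \ref{sec:eq} proves the equilibrium theorem. We apply it twice. The first application, in Section \ref{sec:weak}, gives needles with the non-sharp exponent $N$. In Section \ref{sec:rays} these replace the missing measure contraction property. The second application, in Section \ref{sec:sharp}, gives the exponent $N-1$. Section \ref{sec:ineq} derives Theorem \ref{thm:ineq}.

Two further ideas are borrowed. Re-coupling a part of a transport plan in a branching space is due to Rajala \cite{Raj}. Gaining one dimension by optimizing the lengths of two intervals on a ray is taken from \cite{CM1}.

\section{Discrete needles}\label{sec:discrete}

\subsection{Definitions}

From now on $X$ satisfies $CDD^*(K,N,D)$. Joining small balls by $W_2$-geodesics gives approximate midpoints, so $X$ is a length space. By homogeneity, \eqref{eq:CD} applies to finite measures of equal mass. For $\theta\le D$ we have
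\begin{equation}\label{eq:sigma}
\sigma^{(t)}_{K,N}(\theta)\le C(\theta)\,t,
\end{equation}
where $C:[0,\infty)\to[1,\infty)$ is bounded and non-decreasing, with $C(0+)=1$. We use Kantorovich duality and the gluing lemma freely \cite{Vil}.

Given a $1$-Lipschitz function $u$, write $x\preceq y$ if $u(y)-u(x)=d(x,y)$. Write $\mu\preceq\mu'$ if the two measures have a coupling concentrated on such pairs. Both relations are transitive. For $n<0$ define
\[
\M_n(A,B)=\Big(\frac{A^{1/n}+B^{1/n}}2\Big)^n,\qquad \M_n(A,B)=0\ \text{ if }AB=0 .
\]
This mean is continuous, monotone, $1$-homogeneous and concave, and $\M_n\le2^{-n}\min(A,B)$. For small $\delta$, the positive solutions of
\begin{equation}\label{eq:rec}
h_i=w\,\M_n(h_{i-1},h_{i+1}),\qquad w=\co_{K'/n}(\delta)^{-n}=1+\tfrac12K'\delta^2+O(\delta^4),
\end{equation}
are the sequences $h_i=\ell(i\delta)^n$ with $\ell>0$ and $\ell''+\frac{K'}n\ell=0$.

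\subsection{Balanced weights}

\begin{lem}\label{lem:weights}
Let $p\ge1$ and let $f_0,\dots,f_p$ be real numbers with $f_0>0>f_p$. Suppose that \eqref{eq:rec} has a positive solution on $\{0,\dots,p\}$. Then there are positive numbers $h_0=1,h_1,\dots,h_p$ such that, with $F_j=\sum_{i\le j}f_ih_i$:
\begin{enumerate}
\item $F_j\ge0$ for all $j$, and $F_p=0$;
\item $h_j\le w\M_n(h_{j-1},h_{j+1})$ for $0<j<p$, with equality whenever $F_j>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Q$ be the closed set of non-negative vectors with $h_0=1$ which satisfy $F_j\ge0$ for all $j$ and the inequalities in (2). If $Q$ were unbounded, a normalized limit would have $h_0=0$. Then $h_1=\dots=h_{p-1}=0<h_p$, contradicting $F_p\ge0$. So $Q$ is compact. It contains $(1,\eps g_1,\dots,\eps g_p)$ for a positive solution $g$ of \eqref{eq:rec} and small $\eps$.

Let $h$ be the lexicographically largest element of $Q$. Then $h_1>0$, and the inequalities make all entries positive. We have $F_p=0$, since otherwise $h_p$ could be increased. Suppose that $F_j>0$ and that the inequality at $j$ is strict. Multiply $h_{j+1},\dots,h_p$ by a number $\theta<1$ close to $1$. This preserves the inequalities in (2), the one at $j$ strictly, and replaces $F_k$ by $(1-\theta)F_j+\theta F_k>0$ for $k\ge j$. Now $h_j$ can be increased, a contradiction.
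\end{proof}

Cut the sequence after each index $j$ with $F_j=0$. Every resulting \emph{block} solves \eqref{eq:rec}. Its partial sums of $f_ih_i$ are non-negative and its total sum is zero.

\subsection{Passage to the limit}

Fix $n\in\{N,N-1\}$.

\begin{defn}
An \emph{$\eps$-chain} for $(u,g)$ is a $g$-balanced measure $\sum_{i=0}^p\ell(i\delta)^n\delta_{z_i}$, $p\ge0$, with the following properties. We have $0<\delta\le\eps$; the function $\ell$ is positive on $[0,p\delta]$ and solves $\ell''+\frac{K'}n\ell=0$ with $|K'-K|\le\eps$; and
\[
|u(z_i)-u(z_0)-i\delta|\le\eps,\qquad d(z_i,z_j)\le|u(z_i)-u(z_j)|+\eps .
\]
The pair $(u,f)$ is \emph{$\eps$-approximable} if there are $g\in C_b(X)$ with $\|g-f\|_{L^1}\le\eps$ and a measure $M\le\mm$ such that $\int|g|\,d(\mm-M)\le\eps$ and $M$ is a weak limit of finite sums of $\eps$-chains for $(u,g)$.
\end{defn}

\begin{lem}\label{lem:limit}
Let $u_j$ be $1$-Lipschitz with $u_j\to u$ pointwise, and let $f_j\to f$ in $L^1(\mm)$. If $(u_j,f_j)$ is $\frac1j$-approximable for every $j$, then $\mm=\int\nu\,dq$, where $q$-a.e.\ $\nu$ is an $f$-balanced $n$-needle along $u$.
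\end{lem}

\begin{proof}
Let $g_j,M_j$ be as in the definition. Choose finite sums of chains $M_j'$ so close to $M_j$ that $\mm_j=M_j'+\mm-M_j$ converges weakly to $\mm$, and $\big|\int|g_i-g_j|\,d(\mm_j-\mm)\big|\le1/j$ for $i\le j$. Normalize the chains and decompose $\mm-M_j$ into Dirac masses. This gives measures $q_j$ on $\PP(X)$ with barycenters $\mm_j$. They are tight because their barycenters are. Let $q$ be a subsequential limit; its barycenter is $\mm$.

\emph{Balance.} Put $\Delta_u(\nu,g)=\sup_\chi\big(-\int\chi(u)g\,d\nu\big)$, where $\chi$ runs over continuous non-increasing functions with $|\chi|\le1$. For $g\in C_b$ this is jointly lower semicontinuous in $\nu$ and in the $1$-Lipschitz function $u$. It is $1$-Lipschitz in $g\in L^1(\nu)$. For $i\le j$,
\[
\int\Delta_{u_j}(\nu,g_i)\,dq_j\le\|g_i-g_j\|_{L^1}+2/j .
\]
Hence $\int\Delta_u(\nu,f)\,dq\le2\|g_i-f\|_{L^1}$ for every $i$, and $q$-a.e.\ $\nu$ is $f$-balanced.

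\emph{Shape.} Each $\nu\in\supp q$ is a limit of Dirac masses or of normalized $\frac1j$-chains. Hence $u$ is isometric on $\supp\nu$. If $\nu$ is not a Dirac mass, then $u_\sharp\nu$ is a limit of measures $a_j\delta_j\sum_t\ell_j(t)^n\delta_t$. Here $t$ runs over a progression of step $\delta_j\to0$ spanning an interval $I_j$, and we normalize $\ell_j(0)^2+\ell_j'(0)^2=1$. Along a subsequence, $I_j$ converges to a non-degenerate closed interval $I$, and $\ell_j\to\ell\not\equiv0$ locally uniformly, with $\ell''+\frac Kn\ell=0$.

Since $\ell\ge0$ on $I$, it can vanish only at an endpoint. It does so at most once, by the restriction on $D$ when $K<0$. Thus $a_j$ is bounded, and we may assume $a_j\to a$. Away from the possible zero, convergence of Riemann sums gives $u_\sharp\nu=a\ell^n1_I\,dt$. Finally $a>0$, as $\nu$ is not a Dirac mass.
\end{proof}

\section{The equilibrium theorem}\label{sec:eq}

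\subsection{Abstract formulation}

In this section $Y$ is any complete separable metric space with a probability measure $\mm$ of full support. We are given $g\in C_b(Y)$, numbers $n<0$ and $w,L>0$, and a cost $\omega:Y\times Y\to[0,\infty]$ such that $\min(\omega,3L)$ is Lipschitz.

The cost of a path $\gamma=(z_0,\dots,z_p)$ is $\omega(\gamma)=\sum_i\omega(z_{i-1},z_i)$. Let $\omega^*(x,y)$ be the infimum of the costs of paths from $x$ to $y$, and let $\omega_2(x,y)=\inf_z[\omega(x,z)+\omega(z,y)]$. A \emph{route} is a path with $g(z_0)>0>g(z_p)$. It is \emph{admissible} if $\omega(\gamma)\le2L$. We make two assumptions.

\begin{itemize}
\item[(A)] There is $p_0$ such that admissible routes have at most $p_0$ steps, and the recursion $h_i=w\M_n(h_{i-1},h_{i+1})$ has a positive solution on $\{0,\dots,p_0\}$.
\item[(B)] There is $w'>w$ with the following property. Let $\psi_0,\psi_2,a,b,c\in C_b(Y)$ satisfy $c\ge0$ and
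\begin{gather*}
\psi_0(x)+\psi_2(y)\le\min(2L,\omega_2(x,y))\quad\text{for all }x,y,\\
a(x)+b(y)\le c(z)\quad\text{whenever}\quad\psi_0(x)+\psi_2(y)=\omega(x,z)+\omega(z,y).
\end{gather*}
Let $\pi$ be a finite measure with compact support in $\{\psi_0(x)+\psi_2(y)=\omega_2(x,y)\}$ whose marginals $\mu_0,\mu_2$ have bounded densities. Then
\begin{equation}\label{eq:B}
w'\Big(\int(a(x)+b(y))\,d\pi\Big)_+^{1-n}\le\Big(\frac{S_n(\mu_0)+S_n(\mu_2)}2\Big)^{-n}\int c^{1-n}d\mm .
\end{equation}
\end{itemize}

To each admissible route $\gamma$ attach the weights of Lemma \ref{lem:weights} for $f_i=g(z_i)$, and put $\nu_\gamma=\sum_ih_i\delta_{z_i}$.

\begin{thm}\label{thm:eq}
Assume (A) and (B), and let $0<\eps<1$. There is a measure $M\le\mm$, a weak limit of finite non-negative combinations of the $\nu_\gamma$, such that
\begin{equation}\label{eq:deficit}
\int|g|\,d(\mm-M)\le2\eps\|g\|_\infty+\|g\mm-\eta_1+\eta_2\|_{TV}+\int\min(2,\omega^*/L)\,d\eta
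\end{equation}
for every finite measure $\eta$ on $Y\times Y$ with marginals $\eta_1,\eta_2$.
\end{thm}

\subsection{Proof of Theorem \ref{thm:eq}}

\emph{Step 1: a finite equilibrium.} Let $V_k$ consist of the first $k$ points of a dense sequence, let $P_k:Y\to V_k$ be a Borel nearest-point map, and put $\mm_k=(P_k)_\sharp\mm$. This measure charges every point of $V_k$. Fix $\kappa>0$ with $(1+\kappa)w<w'$. Fix a continuous non-decreasing function $\beta$ equal to $-L$ on $[0,1-\eps]$ and to $2L$ on $[1,\infty)$.

For a non-negative vector $(q_\gamma)$ indexed by the finitely many admissible routes in $V_k$, define the load, the toll and the endpoint fee by
\[
M_k=\sum_\gamma q_\gamma\nu_\gamma=\rho\,\mm_k,\qquad c_k=\frac{2L}\kappa(\rho-1)_+,\qquad e=\beta(\rho).
\]
The price of any route in $V_k$ is
\[
T(\gamma)=e(z_0)+e(z_p)+\omega(\gamma)+\sum_{i=0}^pc_k(z_i).
\]
Inadmissible routes have positive price. So does a route with $q_\gamma\ge1$, because then $\rho(z_0)\ge1$. Apply Brouwer's theorem on the unit cube to the map which sends $q_\gamma$ to the projection of $q_\gamma-T(\gamma)$ onto $[0,1]$. At a fixed point,
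\[
T(\gamma)\ge0\ \text{ for all routes in }V_k,\qquad T(\gamma)=0\ \text{ if }q_\gamma>0 .
\]
Call a route \emph{used} if $q_\gamma>0$.

The endpoints of a used route have $e\le L$, hence $c_k=0$. So a point $z$ with $c_k(z)>0$ is an interior vertex of a used route. It follows that $c_k\le2L$ and $\rho\le1+\kappa$. Replacing that vertex by any $z'\in V_k$ cannot lower the price. Since $\min(\omega,3L)$ is Lipschitz, the functions $c_k$ are therefore Lipschitz uniformly in $k$.

\medskip
\emph{Step 2: potentials.} For $z\in V_k$ consider all paths $\gamma$ in $V_k$ from some $z_0\in\{g>0\}$ to $z$, including the one-point path if $g(z)>0$. Let
\[
\Phi(z)=\min\Big\{L,\ \inf_\gamma\Big[e(z_0)+\omega(\gamma)+\sum_ic_k(z_i)\Big]\Big\}\in[-L,L].
\]
Define $\Phi'$ symmetrically, using paths from $z$ to $\{g<0\}$. Initial and final segments of a used route attain these infima, since otherwise some route would have negative price. In particular $\Phi$ is non-decreasing along used routes. Moreover
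\[
-\Phi(x)-\Phi'(y)\le G(x,y):=\min\Big\{2L,\ \min_{z\in V_k}[\omega(x,z)+c_k(z)+\omega(z,y)]\Big\},
\]
and for consecutive vertices $x,z,y$ of a used route the left side equals $\omega(x,z)+c_k(z)+\omega(z,y)$. Both properties persist if $-\Phi$ and $-\Phi'$ are replaced by the larger functions
\[
\varphi_{0,k}(x)=\min_y[G(x,y)+\Phi'(y)],\qquad\varphi_{2,k}(y)=\min_x[G(x,y)-\varphi_{0,k}(x)].
\]
These are bounded and Lipschitz uniformly in $k$. Extend them and $c_k$ to $Y$ with the same bounds. Along a subsequence they converge, uniformly on compact sets, to $\varphi_0,\varphi_2,c$ with
\begin{equation}\label{eq:pot}
\varphi_0(x)+\varphi_2(y)\le\min\{2L,\ \omega(x,z)+c(z)+\omega(z,y)\}\qquad(x,y,z\in Y).
\end{equation}

\medskip
\emph{Step 3: the toll vanishes.} Define a measure on triples by
\[
\Theta_k=\sum_\gamma q_\gamma\sum_{0<i<p}h_i\,c_k(z_i)^{-n}\,\delta_{(z_{i-1},z_i,z_{i+1})} .
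\]
Its middle marginal is $c_k^{-n}M_k$, because used endpoints pay no toll. Hence
\[
I_k:=\int c_k(z)\,d\Theta_k\ge\int c_k^{1-n}d\mm_k .
\]
Since $h_i\le2^{-n}w\,h_{i\pm1}$, all three marginals are at most a constant times $\mm_k$. Denote the outer ones by $\mu_{0,k},\mu_{2,k}$.

At any point $x$, the numbers $q_\gamma h_{i-1}$ with $z_{i-1}=x$ sum to at most $(1+\kappa)\mm_k(\{x\})$. Jensen's inequality gives, for the entropy relative to $\mm_k$,
\[
S_n(\mu_{0,k})\le(1+\kappa)^{-1/n}\sum_\gamma q_\gamma\sum_{0<i<p}h_i\,c_k(z_i)^{1-n}\Big(\frac{h_{i-1}}{h_i}\Big)^{1/n}.
\]
The same holds for $\mu_{2,k}$ with $h_{i+1}$. Lemma \ref{lem:weights}(2) bounds the average of the two entropies by $((1+\kappa)w)^{-1/n}I_k$.

Let $\Theta$ be a subsequential limit of $\Theta_k$, with outer marginals $\mu_0,\mu_2$, and put $I=\int c(z)\,d\Theta$. Entropy is jointly lower semicontinuous in the measure and the reference measure. Therefore
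\begin{equation}\label{eq:I}
\frac{S_n(\mu_0)+S_n(\mu_2)}2\le((1+\kappa)w)^{-1/n}I,\qquad\int c^{1-n}d\mm\le I .
\end{equation}
Also $\varphi_0(x)+\varphi_2(y)=\omega(x,z)+c(z)+\omega(z,y)$ holds $\Theta$-a.e.

Let $\pi$ be an optimal coupling of $\mu_0,\mu_2$ for the bounded Lipschitz cost $\min(2L,\omega_2)$, with Kantorovich potentials $\psi_0,\psi_2\in C_b(Y)$. Put $a=\varphi_0-\psi_0$ and $b=\varphi_2-\psi_2$. By \eqref{eq:pot} these functions are as required in (B), and
\[
\int(a+b)\,d\pi=\int(a+b)\,d\Theta\ge I .
\]
Outside $R=\{\psi_0+\psi_2=\omega_2\}$ we have $\psi_0+\psi_2=2L$ $\pi$-a.e., and so $a+b\le0$. Thus $\int_R(a+b)\,d\pi\ge I$. Apply \eqref{eq:B} to the restrictions of $\pi$ to compact sets which exhaust $R$ in measure. With \eqref{eq:I} this gives
\[
w'I^{1-n}\le(1+\kappa)w\,I^{1-n}.
\]
Hence $I=0$ and $c\equiv0$. Since $M_k\le(1+\frac\kappa{2L}c_k)\mm_k$, a subsequence of $M_k$ converges weakly to some $M\le\mm$.

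\medskip
\emph{Step 4: little mass is left uncovered.} Put $\chi=\Phi/L$. At a point with $\rho\le1-\eps$ the fee is $-L$. There $\chi=-1$ if $g>0$, and $\chi=1$ if $g<0$, the latter because all routes have non-negative price. Considering separately the cases $\rho\le1-\eps$, $1-\eps<\rho<1$ and $\rho\ge1$, we obtain
\[
|g|(1-\rho)\le-\chi g(1-\rho)+2\eps|g|\qquad\text{on }V_k .
\]
Since $\chi$ is non-decreasing along used routes, summation by parts and Lemma \ref{lem:weights}(1) give $\int\chi g\,dM_k\le0$. As $g\circ P_k\to g$ in $L^1(\mm)$, it follows that
\[
\int|g|\,d(\mm_k-M_k)\le2\eps\|g\|_\infty+\|g\mm-\eta_1+\eta_2\|_{TV}+\int[\chi(P_ky)-\chi(P_kx)]\,d\eta+o(1).
\]
Along any path in $V_k$, the function $\Phi$ increases by at most the cost plus the tolls. Project a fixed path from $x$ to $y$ onto $V_k$ and use $c\equiv0$. This shows that the last integrand has upper limit at most $\min(2,\omega^*(x,y)/L)$. Fatou's lemma yields \eqref{eq:deficit}. \qed

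\section{Localization with the exponent $N$}\label{sec:weak}

\begin{prop}\label{prop:weak}
Let $u$ be $1$-Lipschitz and let $f\in L^1(\mm)$ satisfy $f_+\mm\preceq f_-\mm$. Then $\mm$ is a superposition of $f$-balanced $N$-needles along $u$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:limit} it suffices to show that $(u,f)$ is $\eps$-approximable, with $n=N$, for every $\eps>0$. Choose $g\in C_b(X)$ with bounded support and close to $f$ in $L^1$. Let $r=\diam\supp g$. Choose $K'<K$ close to $K$, so that either $K'>0$, or $K'<0$ and $r<\pi\sqrt{N/K'}$. For small $\delta$ take $Y=X$, $w$ as in \eqref{eq:rec}, $L=\delta^{3/2}$, and
\[
\omega(x,y)=\frac{d(x,y)^2+\delta^2}{2\delta}-u(y)+u(x)=\frac{(d(x,y)-\delta)^2}{2\delta}+\big[d(x,y)-u(y)+u(x)\big].
\]
Both terms on the right are non-negative, and $\min(\omega,3L)$ is Lipschitz.

Along an admissible route the bracketed terms sum to at most $2L$, and each step increases $u$ by $\delta(1+o(1))$, uniformly as $\delta\to0$. Hence $p\delta\le r+o(1)$, and (A) holds with a translate of $\co_{K'/N}$ as $\ell$. For small $\delta$, the blocks of each $\nu_\gamma$ are $\eps$-chains.

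We verify (B). Since $X$ is a length space,
\[
\omega_2(x,y)=\frac{d(x,y)^2}{4\delta}+\delta-u(y)+u(x)\ge\frac{(d(x,y)-2\delta)^2}{4\delta}.
\]
Thus $\pi$ is $W_2$-optimal, and every $W_2$-optimal coupling of $\mu_0,\mu_2$ is concentrated on $\{\psi_0+\psi_2=\omega_2\}$. On this set $\omega_2\le2L$, so $d=2\delta(1+o(1))$. Now $(2\sigma^{(1/2)}_{K,N}(\theta))^N=\co_{K/N}(\theta/2)^{-N}$. Therefore \eqref{eq:CD} provides a $W_2$-midpoint $\mu_1$ with
\[
S_N(\mu_1)\le(w')^{1/N}\,\frac{S_N(\mu_0)+S_N(\mu_2)}2,\qquad w'=1+\tfrac12K\delta^2+o(\delta^2)>w .
\]
Glue optimal couplings of $\mu_0,\mu_1$ and of $\mu_1,\mu_2$. Almost every resulting triple satisfies $\psi_0(x)+\psi_2(y)=\omega(x,z)+\omega(z,y)$. Hence
\[
\int(a+b)\,d\pi\le\int c\,d\mu_1\le\Big(\int c^{1-N}d\mm\Big)^{\frac1{1-N}}S_N(\mu_1)^{\frac{-N}{1-N}},
\]
which gives \eqref{eq:B}.

Finally let $\eta$ be a coupling of $f_+\mm$ and $f_-\mm$ concentrated on $\{x\preceq y\}$. Its marginals are mutually singular, so $x\ne y$ $\eta$-a.e. Dividing nearly minimizing curves into $p=\lfloor d(x,y)/\delta\rfloor$ equal parts gives $\omega^*(x,y)\le\delta/(2p)=o(L)$. By dominated convergence, the last term of \eqref{eq:deficit} tends to zero with $\delta$. The middle term is $\|g-f\|_{L^1}$, and the first is at our disposal.
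\end{proof}

\section{Transport along rays}\label{sec:rays}

In this section $u$ is an arbitrary $1$-Lipschitz function and $S=S_N$. A \emph{stream} over a compact interval $J$ is a finite measure $\Pi$ on isometric curves $\gamma:J\to X$ with $u(\gamma(t))=t$, all lying in one bounded set. Let $\Pi_t$ be its marginal at $t$, and let $\overline\Pi=|J|^{-1}\int_J\Pi_t\,dt$. The notation $\mu\preceq\Pi$ refers to the initial marginal, and $\Pi\preceq\mu'$ to the final one.

\subsection{Spreading and stretching}

\begin{lem}[Spreading]\label{lem:spread}
Let $\mu\preceq\mu'$ have bounded supports and finite entropies. Suppose they are concentrated on $\{u\in A\}$ and $\{u\in B\}$, where $A=[a_0,a_1]$, $B=[b_0,b_1]$ and $a_0<a_1<b_0<b_1$. For every interval $J\subset[a_1,b_0]$ there is a stream $\Pi^J$ over $J$ with $\mu\preceq\Pi^J\preceq\mu'$ and
\[
\frac{S(\overline{\Pi^J})}{|J|^{1/N}}\le C(b_1-a_0)\left[\frac{b_1-\min J}{b_0-a_1}\,\frac{S(\mu)}{|A|^{1/N}}+\frac{\max J-a_0}{b_0-a_1}\,\frac{S(\mu')}{|B|^{1/N}}\right].
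\]
All the $\Pi^J$ are restrictions of a single stream over $[a_1,b_0]$.
\end{lem}

\begin{proof}
Write $\mu=\rho\mm$, $\mu'=\rho'\mm$ and $s=1-1/N$. Apply Proposition \ref{prop:weak} to $f=\rho-\rho'$. For a needle $\nu$ put $F=\int\rho\,d\nu=\int\rho'd\nu$. If $F>0$, the needle contains a curve $\gamma_\nu$ over $[a_1,b_0]$. The stream $\Pi=\int F\delta_{\gamma_\nu}dq$ satisfies $\mu\preceq\Pi\preceq\mu'$.

Let $t_0$ minimize $\ell$ on the part of the needle over $A$. We claim that
\[
F^s\ell(t_0)\le|A|^{-1/N}\int\rho^sd\nu .
\]
This is trivial if $\ell(t_0)=0$. Otherwise there is no atom over $A$, so $\nu(u\in A)\le|A|\ell(t_0)^N$, and the claim is H\"older's inequality. The analogous bound holds at a point $t_1\in B$. For $t=(1-r)t_0+rt_1$ with $0\le r\le1$, the equation for $\ell$ and \eqref{eq:sigma} give
\[
\ell(t)\le C(b_1-a_0)\,[(1-r)\ell(t_0)+r\ell(t_1)].
\]
The measure $\overline{\Pi^J}$ is the superposition of the measures $|J|^{-1}F\ell(u)^{-N}1_J(u)\,\nu$. Since $\mm=\int\nu\,dq$, Jensen's inequality gives
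\[
S(\overline{\Pi^J})\le|J|^{-s}\int F^s\int_J\ell(t)\,dt\,dq .
\]
Combining the three estimates proves the lemma.
\end{proof}

\begin{lem}[Stretching]\label{lem:stretch}
Let $\Pi\preceq\Pi'$ be streams over disjoint intervals $J,J'$, with $S(\overline\Pi),S(\overline{\Pi'})<\infty$, and let $0<t<1$. There is a measure $\lambda$ concentrated on $\{u\in(1-t)J+tJ'\}$ with $\overline\Pi\preceq\lambda\preceq\overline{\Pi'}$ and
\[
S(\lambda)\le\sup_{\theta\in J'-J}\sigma^{(1-t)}_{K,N}(\theta)\,S(\overline\Pi)+\sup_{\theta\in J'-J}\sigma^{(t)}_{K,N}(\theta)\,S(\overline{\Pi'}).
\]
\end{lem}

\begin{proof}
Glue the streams and match their parameters by the increasing affine map $J\to J'$. This couples $\overline\Pi$ and $\overline{\Pi'}$ on $\{x\preceq y\}$, and it projects under $u$ to the optimal coupling on the line. Since $d(x,y)\ge|u(y)-u(x)|$, it is $W_2$-optimal, and every $W_2$-optimal coupling is concentrated on $\{x\preceq y\}$. Take for $\lambda$ the measure $\mu_t$ of \eqref{eq:CD}.
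\end{proof}

\subsection{An inequality for thin slabs}

For finite measures $A,B$ on the same space, $\int\M_n(dA,dB)$ is defined through their densities with respect to $A+B$. It is concave and $1$-homogeneous, hence superadditive. On a compact space it is weakly upper semicontinuous.

\begin{prop}\label{prop:slab}
Let $n=N-1$, let $\delta>0$ be small, and let $w''<w_*:=\co_{K/N}(\delta)^{-N}$. The following holds for all sufficiently small $\tau$, independently of $u$. Let $P\subset\{0\le u\le\tau\}$ and $Q\subset\{2\delta\le u\le2\delta+\tau\}$ be compact, let $I\subset[\delta,\delta+\tau]$ be a closed interval, and put
\[
Z=\{z:\ u(z)\in I,\ x\preceq z\preceq y\text{ for some }x\in P,\ y\in Q\}.
\]
Let $A,B$ be measures on $\{(x,y)\in P\times Q:x\preceq y\}$ such that the first marginal of $A$ and the second marginal of $B$ are at most $\mm$. Then
\[
\mm(Z)\ge w''\,\frac{|I|}\tau\int\M_n(dA,dB).
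\]
\end{prop}

\begin{proof}
\emph{Step 1: constant ratio.} Let $\mu\preceq\mu'$ be probability measures on $P$ and $Q$, with $\mu\le\mm/V_0$ and $\mu'\le\mm/V_2$. We claim that there is a measure $\lambda$ on $Z$ with $\mu\preceq\lambda\preceq\mu'$ such that
\begin{equation}\label{eq:carrier}
\mm(E)\ge w''\frac{|I|}\tau\M_n(V_0,V_2)\quad\text{for every Borel set $E$ carrying }\lambda .
\end{equation}
Truncating both $V_i$ at $\Lambda\min(V_0,V_2)$ changes $\M_n(V_0,V_2)$ by a factor which tends uniformly to $1$ as $\Lambda\to\infty$. So we may assume that $V_0/V_2$ lies in a fixed compact subset of $(0,\infty)$.

Put $v_i=V_i^{1/n}$. Choose intervals $J_0\subset[\tau,5\tau]$ and $J_2\subset[2\delta-3\tau,2\delta]$ with
\[
\tfrac12(J_0+J_2)=I,\qquad|J_i|=\frac{2v_i|I|}{v_0+v_2}.
\]
We have $S(\mu)\le V_0^{1/N}$ and $S(\mu')\le V_2^{1/N}$. Lemma \ref{lem:spread} gives streams $\mu\preceq\Pi^{J_0}\preceq\Pi^{J_2}\preceq\mu'$ with
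\[
S(\overline{\Pi^{J_i}})\le(1+o(1))\,(V_i|J_i|/\tau)^{1/N}\qquad(\tau\to0).
\]
Apply Lemma \ref{lem:stretch} with $t=1/2$. Since $V_iv_i=v_i^N$, we obtain
\[
S(\lambda)\le(1+o(1))\frac{w_*^{1/N}}2\Big(\frac{2|I|}\tau\Big)^{1/N}(v_0+v_2)^{1-1/N}
=(1+o(1))\Big(w_*\frac{|I|}\tau\M_n(V_0,V_2)\Big)^{1/N}.
\]
Jensen's inequality gives $\mm(E)^{1/N}\le S(\lambda)$. As $N<0$, \eqref{eq:carrier} follows.

\medskip
\emph{Step 2: different ratios do not overlap.} By compactness we may assume that $(A,B)$ maximizes $\int\M_n(dA,dB)$ under the stated constraints. Put $\Omega=A+B$ and $s=dB/d\Omega$. Partition $(\eps,1-\eps]$ into finitely many intervals $H=(s_-,s_+]$, and let $\Omega_H$ be the restriction of $\Omega$ to $\{s\in H\}$. Whenever its mass $|\Omega_H|$ is positive, Step 1 applies to the marginals of $\Omega_H/|\Omega_H|$, with $V_0=(1-s_+)|\Omega_H|$ and $V_2=s_-|\Omega_H|$. It gives a measure $\lambda_H$.

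We claim that the $\lambda_H$ are mutually singular. Suppose that $\lambda_H$ and $\lambda_{H'}$ have a non-zero common part, where $s\le s_0$ on $H$ and $s>s_0$ on $H'$. Glue along this common part. We obtain a non-zero measure $\eta$ on pairs $x\preceq y$ in $P\times Q$, which has the same first marginal as some $\Omega'\le\Omega_H$ and the same second marginal as some $\Omega''\le\Omega_{H'}$. For small $r>0$ the pair
\[
A+r(1-s_0)(\eta-\Omega'),\qquad B+rs_0(\eta-\Omega'')
\]
satisfies the constraints. By superadditivity, its value exceeds that of $(A,B)$ by at least
\[
r\Big[\M_n(1-s_0,s_0)|\eta|-(1-s_0)\!\int\partial_1\M_n(1-s,s)\,d\Omega'-s_0\!\int\partial_2\M_n(1-s,s)\,d\Omega''\Big]+o(r).
\]
Here $\partial_1\M_n(1-s,s)$ increases in $s$, and $\partial_2\M_n(1-s,s)$ strictly decreases. By Euler's identity at $s_0$ the bracket is positive. This contradicts maximality and proves the claim.

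The $\lambda_H$ are thus carried by disjoint subsets of $Z$. Sum \eqref{eq:carrier} over $H$, refine the partition, and let $\eps\to0$.
\end{proof}

\subsection{Transport by multiples of a fixed step}

In the second application of Theorem \ref{thm:eq}, routes will advance $u$ in steps of size $\delta$. The next proposition shows that this restriction loses little mass. For $N\in(-1,0)$ the needles of Proposition \ref{prop:weak} may have atoms, so it is not enough to slide mass along them.

\begin{prop}\label{prop:step}
Let $f\in L^1(\mm)$ satisfy $f_+\mm\preceq f_-\mm$, and let $\eps>0$. There are arbitrarily small $\delta>0$ for which some measure $\eta$ on
\[
\{(x,y):\ x\preceq y,\ u(y)-u(x)\in\{\delta,2\delta,\dots\}\}
\]
has absolutely continuous marginals and satisfies $\|f\mm-\eta_1+\eta_2\|_{TV}\le\eps$.
\end{prop}

\begin{proof}
Discard a small part of a coupling of $f_+\mm$ and $f_-\mm$, and split the rest into finitely many pieces. We can arrange that the marginals $\mu\preceq\mu'$ of each piece have bounded densities and bounded supports, and that their ranges of $u$ are separated by a gap. It suffices to treat each piece, with a common $\delta$. Lemma \ref{lem:spread}, applied on the middle third of the gap, gives $\mu^*$ with $\mu\preceq\mu^*\preceq\mu'$ and $S(\mu^*)<\infty$.

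Let $\mu_j$ be the restriction of $\mu$ to $\{j\delta\le u<(j+1)\delta\}$. Split $\mu^*=\sum\mu_j^*$ with $\mu_j\preceq\mu_j^*$. Then $\sum S(\mu_j)=S(\mu)$ and $\sum S(\mu^*_j)\le S(\mu^*)$. Below, $\Lambda$ is large, $\delta$ is sufficiently small depending on $\Lambda$, and $C$ is independent of $\Lambda,\delta,j$. We claim that there are streams $\Pi^j$ over $[(j+1)\delta,(j+2)\delta]$ with
\begin{equation}\label{eq:claim}
\mu_j\preceq\Pi^j\preceq\mu_j^*,\qquad S(\overline{\Pi^j})\le S(\mu_j)+\frac C\Lambda\big(S(\mu_j)+S(\mu_j^*)\big).
\end{equation}

To prove this, translate $u$ so that $j=0$. Let $E$ be the infimum of $S(\lambda)$ over measures concentrated on $\{\Lambda\delta\le u\le(\Lambda+2)\delta\}$ with $\mu_0\preceq\lambda\preceq\mu_0^*$. It is finite by Lemma \ref{lem:spread}. Take a competitor $\lambda$ of finite entropy. Lemma \ref{lem:spread} for $\mu_0\preceq\lambda$ gives a stream $\Pi$ over $[\delta,2\delta]$ with
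\begin{equation}\label{eq:near}
S(\overline\Pi)\le S(\mu_0)+\frac C\Lambda\big(S(\mu_0)+S(\lambda)\big).
\end{equation}
Let $J'$ be the interval of length $\Lambda^{-2}$ which ends where the middle third begins. Lemma \ref{lem:spread} for $\lambda\preceq\mu_0^*$ gives a stream $\Pi'$ over $J'$ with
\[
S(\overline{\Pi'})\le C_\Lambda\big(S(\lambda)+S(\mu_0^*)\big).
\]
Now $\Pi\preceq\lambda\preceq\Pi'$. Choose $t\le C\Lambda\delta$ so that $(1-t)[\delta,2\delta]+tJ'$ begins at $\Lambda\delta$. This interval has length at most $2\delta$. Hence Lemma \ref{lem:stretch} produces a new competitor, whose entropy is at most $CS(\overline\Pi)+C\Lambda\delta\,S(\overline{\Pi'})$ by \eqref{eq:sigma}. Letting $S(\lambda)\to E$ yields
\[
E\le CS(\mu_0)+\frac C\Lambda E+C_\Lambda\delta\,\big(E+S(\mu_0^*)\big).
\]
Absorbing the terms in $E$, we get $E\le C(S(\mu_0)+S(\mu_0^*))$. Now \eqref{eq:near}, for a nearly optimal $\lambda$, proves \eqref{eq:claim}.

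The measure $\bar\mu=\sum_j\overline{\Pi^j}$ is obtained from $\mu$ by moving mass at most $2\delta$. Its summands are mutually singular, so $S(\bar\mu)\le S(\mu)+C/\Lambda$. Let $\Lambda\to\infty$ and $\delta\to0$. The densities converge weakly in $L^{1-1/N}(\mm)$, and then strongly by uniform convexity. Thus $\bar\mu\to\mu$ in total variation.

The same construction for $-u$ gives streams between $\mu^*$ and $\mu'$, over intervals of the grid $\delta\mathbb Z$, whose averages sum to a measure $\bar\mu'\to\mu'$. Glue the two families through $\mu^*$. Evaluate both curves at a common residue modulo $\delta$, chosen uniformly at random. The resulting coupling of $\bar\mu$ and $\bar\mu'$ is the required $\eta$.
\end{proof}

\section{Localization with the sharp exponent}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n=N-1$. Approximate $f$ in $L^1$ by functions $f_j$ with bounded support and mean zero. Kantorovich duality gives $1$-Lipschitz functions $u_j$ for which $(f_j)_+\mm\preceq(f_j)_-\mm$. After adding constants and passing to a subsequence, $u_j$ converges pointwise. By Lemma \ref{lem:limit}, it therefore suffices to prove that $(u,f)$ is $\eps$-approximable for every $\eps>0$ whenever $f_+\mm\preceq f_-\mm$.

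\medskip
\emph{Step 1: the setting.} Choose $g$ and $K'<K$ as in the proof of Proposition \ref{prop:weak}. Choose a small $\delta$ and a measure $\eta$ by Proposition \ref{prop:step}. The number $w$ of \eqref{eq:rec} is then smaller than $w_*=1+\frac12K\delta^2+O(\delta^4)$. Fix $w<w'<w''<w_*$. Next take $\tau=\delta/k$ with $k$ a large integer, and finally take $L$ much smaller than $\tau$. Adding a constant to $u$, we may assume that $\mm(u\in\tau\mathbb Z)=0$.

Let $Y_j$ be the closure of $\{j\tau<u<(j+1)\tau\}$, and let $Y$ be the disjoint union of the $Y_j$. Give it the metric $\min(d,1)$ on each layer and distance $1$ between layers. The measures $\mm,\eta$ and the function $g$ lift to $Y$. Define
\[
\omega(x,y)=d(x,y)-u(y)+u(x)\quad\text{if }x\in Y_j,\ y\in Y_{j+k}\text{ for some }j,
\]
and $\omega=\infty$ otherwise. Along an admissible route,
\[
|u(z_i)-u(z_0)-i\delta|\le\tau,\qquad d(z_i,z_j)\le|u(z_i)-u(z_j)|+2L .
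\]
So (A) holds as before, and the blocks of each $\nu_\gamma$ project to $\eps$-chains in $X$. Since $X$ is a length space, $\omega^*=0$ $\eta$-a.e. Hence the right side of \eqref{eq:deficit} is as small as we wish. It remains to verify (B).

\medskip
\emph{Step 2: an exact order.} Let $\psi_0,\psi_2,a,b,c,\pi$ be as in (B). The measure $\pi$ is a sum of parts supported in the sets $Y_{j-k}\times Y_{j+k}$, and the entropies of their marginals add. By H\"older's inequality it suffices to prove \eqref{eq:B} for one part, with $\int_{Y_j}c^{1-n}d\mm$ on the right. We may take $j=k$. On $Y_0\times Y_{2k}$ the length property gives $\omega_2(x,y)=d(x,y)-u(y)+u(x)$.

Let $P,Q$ be the projections of $\supp\pi$. Adding opposite constants to $\psi_0,\psi_2$, assume $\sup_{Y_0}\psi_0=0$. Then $\psi_2\le2L$. Define
\[
v(z)=\inf_{x\in Y_0}\,[u(x)-\psi_0(x)+d(x,z)],\qquad z\in X .
\]
This function is $1$-Lipschitz and $v\ge u$. From now on $\preceq$ refers to $v$. We have $v\le u-\psi_0$ on $Y_0$ and $v\ge u+\psi_2$ on $Y_{2k}$. For $(x,y)\in\supp\pi$ these bounds give $v(y)-v(x)\ge d(x,y)$. Hence $x\preceq y$, and
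\begin{equation}\label{eq:v}
v=u-\psi_0\ \text{ on }P,\qquad v=u+\psi_2\ \text{ on }Q .
\end{equation}
If $z\preceq y\in Q$, then $v(z)=v(y)-d(z,y)\le u(z)+2L$. Consequently
\[
v(P)\subset[0,\tau+2L],\qquad v(Q)\subset[2\delta,2\delta+\tau+2L].
\]
Let $Z$ be the set of Proposition \ref{prop:slab} for $v,P,Q$ and $I=[\delta+3L,\delta+\tau-L]$. Then $Z\subset Y_k$. For $z\in Z$ put
\[
\hat a(z)=\max\{a(x):x\in P,\ x\preceq z\},\qquad\hat b(z)=\max\{b(y):y\in Q,\ z\preceq y\}.
\]
These functions are upper semicontinuous. If $x\in P$, $y\in Q$ and $x\preceq z\preceq y$, then \eqref{eq:v} gives $\psi_0(x)+\psi_2(y)=\omega(x,z)+\omega(z,y)$. Therefore $\hat a+\hat b\le c$ on $Z$.

\medskip
\emph{Step 3: integration over level sets.} Let $\rho_0,\rho_2$ be the densities of the marginals of $\pi$, and put $W(x,y)=\M_n(1/\rho_0(x),1/\rho_2(y))$. Then
\[
\int W^{1/n}d\pi=\frac{S_n(\mu_0)+S_n(\mu_2)}2 .
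\]
Apply Proposition \ref{prop:slab}, with thickness $\tau+2L$, to $P\cap\{a\ge s\}$, $Q\cap\{b\ge t\}$ and the corresponding restrictions of $A=\pi/\rho_0(x)$ and $B=\pi/\rho_2(y)$. For small $L$ we have $w''|I|/(\tau+2L)\ge w'$, so
\[
w'\int_{\{a\ge s,\ b\ge t\}}W\,d\pi\le\mm\big(Z\cap\{\hat a\ge s,\ \hat b\ge t\}\big).
\]
Integrating against $n(n-1)(s+t)_+^{-n-1}\,ds\,dt$ gives
\[
w'\int(a+b)_+^{1-n}\,W\,d\pi\le\int_Z(\hat a+\hat b)_+^{1-n}d\mm\le\int_{Y_k}c^{1-n}d\mm .
\]
Finally, H\"older's inequality gives
\[
\Big(\int(a+b)_+\,d\pi\Big)^{1-n}\le\Big(\int W^{1/n}d\pi\Big)^{-n}\int(a+b)_+^{1-n}\,W\,d\pi .
\]
This proves \eqref{eq:B}, and Theorem \ref{thm:eq} completes the proof.
\end{proof}

\section{Functional inequalities: explicit lower bounds}\label{sec:ineq}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
(1) Apply Theorem \ref{thm:main} to $f=|\varphi|^{p-2}\varphi$. The function $\varphi$ vanishes on almost every Dirac needle. Every other needle belongs to $\mathfrak M_{K,N,D}$, and the derivative of $\varphi$ along it is bounded by $|\nabla\varphi|$. Integrate the one-dimensional inequalities with respect to $q$.

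(2) Assume $0<\mm(A)<1$ and take $f=1_A-\mm(A)$. Almost every needle has $\nu(A)=\mm(A)$, so it is not a Dirac mass. The $r$-neighbourhood of $A$ contains the $r$-neighbourhood of $A\cap\supp\nu$ in the needle. Fatou's lemma gives the assertion.

(3) Take $f=1_{A_0}/\mm(A_0)-1_{A_1}/\mm(A_1)$. Then $\nu(A_i)=r_\nu\,\mm(A_i)$ for $i=0,1$, where $\int r_\nu\,dq=1$. The one-dimensional inequality and its monotonicity in $\theta$ \cite[Section 3.3]{Cal} state that a model measure satisfies
\[
\nu(A_t)\ge\big(\tau^{(1-t)}\nu(A_0)^{1/N}+\tau^{(t)}\nu(A_1)^{1/N}\big)^N\qquad\text{if }r_\nu>0 .
\]
For a Dirac mass this is immediate. The right side is linear in $r_\nu$, and integration finishes the proof.
\end{proof}

\begin{proof}[Proof of the second identity in \eqref{eq:Lich}]
Put $a=(1-N)/2\in(\frac12,1]$ and $k=K/(1-N)$. By exhaustion it suffices to consider densities $\ell^{N-1}$ on compact intervals, with $\ell>0$ and $\ell''=k\ell$. Let $\varphi$ be a non-constant Neumann eigenfunction with eigenvalue $\lambda$. As in \cite{PW,Cal}, the function $y=\ell^{-a}\varphi'$ vanishes at the endpoints and solves
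\[
-y''+\Big[a^2k-a(1-a)\big((\ell'/\ell)^2-k\big)\Big]y=\lambda y .
\]
If $\ell$ has no real zero, then $(\ell'/\ell)^2\le k$. If it vanishes at $t_0$, then $(\ell'/\ell)^2-k\le(t-t_0)^{-2}$. Since $0\le a(1-a)\le\frac14$, Hardy's inequality gives $\lambda\ge a^2k=K(1-N)/4$. For $\ell=e^{\sqrt k\,t}$ on $[0,R]$ the gap is $a^2k+\pi^2/R^2$, so the bound is optimal.
\end{proof}

\section{Epilogue}

In negative dimension, the entropy inequality \eqref{eq:CD} alone reduces sharp inequalities to the model intervals. Theorem \ref{thm:main} performs in one step the two reductions which, on manifolds, are carried out by Klartag's theorem and by Calderon's classification of extreme points.

Two cases treated in \cite{Cal} for manifolds are not covered here. One is the endpoint $N=0$. The other is the range $\pi\sqrt{N/K}\le D<\pi\sqrt{(N-1)/K}$ when $K<0$, where the coefficients of the reduced condition are no longer bounded. We do not know whether Theorem \ref{thm:main} holds in that range under the full condition $CD(K,N)$.

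\end{document}
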